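# Cube-root fluctuation bounds for the quenched KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the KPZ equation on the line in a bounded quenched random environment of fixed strength, driven by a sufficiently large force. For almost every slope of the initial line, we prove that the height at time $t$ differs from its deterministic limit by at most $t^{1/3+o(1)}$, and that characteristics wander by at most $t^{2/3+o(1)}$. These are the upper bounds predicted by KPZ universality. No weak-noise limit is taken. Because the environment depends on the solution, the equation is not convex and is not linearised by the Cole–Hopf transform. The main new ingredient is a deterministic substitute for convexity: the lead of one solution over another, measured in time, is almost a supermartingale along characteristics.

## 1 Introduction

Consider a curve in the plane, the graph of $u(t,\cdot)$, which is pushed through a frozen random medium according to the *quenched KPZ equation*

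$$\partial_t u=\partial_x^2u+(\partial_xu)^2+1+\eta(x,u),\qquad x\in\mathbb R. \tag{1.1}$$

The medium is a bounded function of a Gaussian field with finite dependence length. More precisely, let $\xi$ be a white noise on $\mathbb R^2$, let $\rho_1,\rho_2\in C_c^\infty(\mathbb R^2)$, and let $\Phi:\mathbb R\to\mathbb R$ be smooth with $\Phi,\Phi',\Phi''$ bounded. We set

$$\eta=\rho_2*\Phi(\rho_1*\xi),\qquad \varepsilon=\|\Phi\|_\infty\max_{|k|\le2}\|\partial^k\rho_2\|_{L^1}. \tag{1.2}$$

Then $\eta$ and its derivatives up to order two are bounded by $\varepsilon$. We take $\varepsilon$ small but *fixed*.

This covers any disorder of the form (1.2) under a strong force. Indeed, if $u$ solves $\partial_tu=\partial_x^2u+\lambda(\partial_xu)^2+F+\eta(x,u)$ with $\lambda>0$, then $\lambda u(t/\lambda F,x/\sqrt{\lambda F})$ solves an equation of the form (1.1), and $\varepsilon$ is small once $F$ is large.

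Gerasimovičs, Hairer and Matetski [GHM] showed that the quenched KPZ equation and the directed mean curvature flow converge to the KPZ equation when the disorder is sent to zero. They point to the fixed-disorder problem as a much harder conjecture: the solution should approach the KPZ fixed point [MQR] under the 1:2:3 scaling. In particular, heights should fluctuate on the scale $t^{1/3}$ and be correlated over distances $t^{2/3}$. Our aim is to prove the corresponding upper bounds.

We write $X\prec Y$ if, for all $\kappa,A>0$, one has $\mathbb P(|X|>t^\kappa Y)\le t^{-A}$ for large $t$. Let $u_\theta$ be the solution of (1.1) with $u_\theta(0,x)=\theta x$.

**Theorem 1.1.** *There is a universal constant $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, there is a convex function $H$ with $|H(\theta)-1-\theta^2|\le\varepsilon$ and the following properties.*

1. *For every $\theta$, one has $u_\theta(t,0)-tH(\theta)\prec t^{1/2}$ and, uniformly in $1\le|x|\le t$,*
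$$u_\theta(t,x)-u_\theta(t,0)-\theta x\prec|x|^{1/2}.$$
2. *Call $\theta$ regular if $H(\theta+\delta)+H(\theta-\delta)-2H(\theta)=O(\delta^2)$ as $\delta\to0$. For every regular $\theta$, and hence for Lebesgue-almost every $\theta$,*
$$u_\theta(t,0)-tH(\theta)\prec t^{1/3}.$$

*In particular, for regular $\theta$ one has $\operatorname{Var}u_\theta(t,0)\le t^{2/3+o(1)}$, and almost surely $|u_\theta(t,0)-tH(\theta)|\le t^{1/3+o(1)}$.*

We will see that $\partial_tu>0$, so the curve reaches each point $(x,y)$ above its initial position at a unique *arrival time* $T_\theta(x,y)$. The response of $u(t,x)$ to a small change of the environment is carried by a diffusion $(\gamma_s)_{s\le t}$, run backwards in time from $\gamma_t=x$. We call it the *characteristic*; see Section 2.1.

**Theorem 1.2.** *Let $\varepsilon\le\varepsilon_0$ and let $\theta$ be regular. Under the joint law of the environment and the characteristic from $(t,0)$, uniformly in $s\in[0,t]$,*
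$$\gamma_s-(t-s)H'(\theta)\prec t^{2/3}.$$
*Moreover, for all $\kappa,A>0$, all large $h$ and all $r\ge h^{2/3+\kappa}$,*
$$\big|\operatorname{Cov}\big(T_\theta(0,h),T_\theta(r,\theta r+h)\big)\big|\le h^{-A}.$$

To our knowledge, no bound with an exponent below $1/2$ was known for (1.1) at fixed $\varepsilon$. For curvature-driven fronts in quenched media, the quantitative homogenisation results of Armstrong and Cardaliaguet [AC] and of Fischer and Ingmanns [FI] give algebraic errors far above the KPZ scale; the error in [FI] corresponds to the exponent $8/9$. In the related but variational setting of rotationally invariant first passage percolation, the exponent $1/2$ was recently lowered by a small unspecified amount [BSS, ABR].

**Remark 1.3.** These results fall short of the full conjecture. We prove no matching lower bound and identify no limit law. We do not show that a prescribed slope, such as $\theta=0$, is regular. Boundedness of $\eta$ is used throughout, whereas the environment in [GHM] is Gaussian.

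### 1.1 A substitute for convexity

Arguments leading to the exponent $1/3$ usually locate the characteristic by comparing solutions with different slopes [NP, CG, BCS, BQS]. For polymers and passage times this comparison comes from convexity in the initial condition. For particle systems it has to be supplied by a coupling, the "microscopic concavity" of [BKS].

Neither is available for (1.1). The Cole–Hopf transform $Z=e^u$ gives
$$\partial_tZ=\partial_x^2Z+\big(1+\eta(x,\log Z)\big)Z,$$
whose nonlinearity is neither convex nor concave. Two solutions at different heights see independent parts of the medium.

We therefore compare two solutions $u,\tilde u$ at the same place and at different times. If $\tilde T$ is the arrival time of $\tilde u$, the *lead* of $\tilde u$ is
$$\Delta(t,x)=t-\tilde T\big(x,u(t,x)\big).$$
Theorem 3.1 states that, in every environment, $\Delta$ is unlikely to grow by more than a power of $\log t$ along a characteristic of $u$. Its proof replaces $\Delta$ by an infimum over shifts in space and time, in the spirit of concavity maximum principles [K, ALL]. The penalty in this infimum is a concave function of a Li–Yau quantity [LY]. This keeps the estimate uniform across steep facets and strong shocks, which cannot be excluded at fixed $\varepsilon$.

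### 1.2 Translation invariance and the variance

The second ingredient bounds the variance by the wandering of characteristics, as in [CG, BCS, BQS]. Those works use an explicit invariant measure, which is not known here. We use instead that translations are rotations of the Gaussian space. The derivative of a covariance along a translation is then an antisymmetric functional of two characteristics, and everything that happens after they meet cancels.

Gaussian integration by parts was used in a related way by Gu and Quastel [GQ] for the KPZ equation, and in [RSZZ] for the O'Connell–Yor polymer.

### 1.3 Outline of the paper

Section 2 contains deterministic bounds and the definition of characteristics. Section 3 proves the estimate on the lead. Section 4 bounds fluctuations in terms of encounters of characteristics. In Section 5 we construct $H$ and locate the characteristics. Section 6 combines these results in an iteration on the exponent.

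### 1.4 Notation and definitions

A *solution* always has an affine initial condition, with slope in a fixed compact set. Constants may depend on this set and on $\rho_1,\rho_2,\Phi$, except in Lemmas 2.1 and 3.2, where they are universal. We write $\lesssim$ for an inequality up to such a constant. The large parameter in $\prec$ may be $t$, $h$ or $n$, as the context indicates.

For a solution $u$ we set
$$p=\partial_xu,\qquad a=\partial_x^2u,\qquad w=\partial_tu,\qquad \mathcal L=\partial_t-\partial_x^2-2p\,\partial_x .$$
The functions $\eta,\eta_x,\eta_y$ are evaluated at $(x,u(t,x))$ unless indicated otherwise. We write $P_t$ for the heat kernel of $\partial_x^2$, and Brownian motions have generator $\partial_x^2$.

## 2 Deterministic estimates

Sections 2 and 3 hold for every realisation of $\eta$. By standard parabolic theory [LSU], solutions are global and smooth, and their derivatives are bounded on bounded time intervals. If the initial slope is $\theta$, the comparison principle gives

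$$|u(t,x)-u(0,x)-(1+\theta^2)t|\le\varepsilon t. \tag{2.1}$$

Differentiating (1.1) gives

$$\mathcal Lw=\eta_yw,\qquad \mathcal Lp=\eta_x+p\,\eta_y . \tag{2.2}$$

The following lower bound on the speed is of Li–Yau type. Compare also the Lipschitz estimate of Lions and Souganidis [LS].

**Lemma 2.1.** *If $\varepsilon$ is small enough, then $w\ge\frac34(1+p^2)$.*

*Proof.* Let $Q_0=w-\frac34p^2$, so that $Q_0\ge1-\varepsilon\ge\frac34$ initially. By (2.2),
$$\mathcal LQ_0=\tfrac32a^2+\eta_yw-\tfrac32p(\eta_x+p\eta_y).$$
Where $Q_0\le\frac34$, the equation gives $-a\ge\frac18(1+p^2)+(\frac34-Q_0)$, and so $1+p^2+|w|\lesssim|a|$. There we have $\mathcal LQ_0\ge\frac32a^2-C\varepsilon|a|\ge0$. The maximum principle concludes the proof. ∎

It follows that

$$|a|\le w,\qquad a\ge-\tfrac12(1+p^2). \tag{2.3}$$

The arrival time $T$ is defined on the half-plane above the initial line. Since $\nabla T=(-p,1)/w$, it is $2$-Lipschitz.

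**Lemma 2.2.** *For $n\ge3$ and $t\le n$, one has $|p|\lesssim\log n$, $\;w\lesssim(\log n)^2$ and $|\partial_xw|\lesssim(\log n)^3$.*

*Proof.* For $0<\tau\le t$, the function $u(t,\cdot)$ is within $\varepsilon\tau$ of $\tau+\log(P_\tau*e^{u(t-\tau,\cdot)})$, whose second derivative is at least $-1/(2\tau)$. Taking $\tau=|h|\le t$ gives
$$u(t,x+2h)-2u(t,x+h)+u(t,x)\ge-|h|.$$
Thus $g(h)=(u(t,x+h)-u(t,x))/|h|$ satisfies $g(h)\le g(2h)+\frac12$ for $|h|\le t$. By (2.1), $g(h)\le C$ for $|h|\ge t$. Hence $g(h)\le C(1+\log_+(t/|h|))$.

Suppose that $p(t,x)=M\ge2$. By (2.3), $\partial_x\arctan p\ge-\frac12$, so $p\ge cM$ on $[x,x+1/M]$. Therefore $cM\le g(1/M)\lesssim1+\log_+(tM)$, and $M\lesssim\log n$. Negative slopes are treated in the same way, using an interval to the left of $x$.

Finally, rescale space by $\log n$ and time by $(\log n)^2$. The rescaled solution has bounded slope and solves a semilinear heat equation with uniformly smooth coefficients. Interior Schauder estimates [LSU] give the other two bounds. They hold up to time zero because the initial condition is affine. ∎

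For Lagrangian minimisers, logarithmic bounds of this kind appear in [KKS].

### 2.1 Characteristics

Let $Z=e^u$ and $V=1+\eta+\eta_y\in[0,2]$. The positive function $Zw=\partial_tZ$ solves the linear equation $\partial_t(Zw)=\partial_x^2(Zw)+VZw$.

The law $\mathbf P_{t,x}$ of the characteristic is defined by its density

$$\exp\Big(\int_0^tV(s,\gamma_s)\,ds\Big)\frac{(Zw)(0,\gamma_0)}{(Zw)(t,x)} \tag{2.4}$$

with respect to Brownian motion run backwards from $\gamma_t=x$. By Doob's transform, it is the backward diffusion associated with
$$\mathcal A=\partial_t-\partial_x^2-2\Big(p+\frac{\partial_xw}{w}\Big)\partial_x,\qquad \mathcal A(G/w)=w^{-1}(\mathcal L-\eta_y)G.$$
We use three consequences of (2.4).

**(C1)** Given the path outside a time interval of length $\ell$, its law inside has a density between $e^{-2\ell}$ and $e^{2\ell}$ with respect to the Brownian bridge.

**(C2)** The transition density from $(s,x)$ to $(s-h,y)$ is at least $P_h(x-y)(Zw)(s-h,y)/(Zw)(s,x)$.

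**(C3)** One has $\mathbf P_{t,x}(\sup_s|\gamma_s-x|\ge L)\lesssim\exp(Ct-L^2/8t)$. Indeed, (2.4) is at most $Ce^{2t+C|\gamma_0-x|}$, and we apply the Cauchy–Schwarz inequality.

Write $\zeta_s=(\gamma_s,u(s,\gamma_s))$ for the position of the characteristic in the plane. Perturb $\eta$ infinitesimally in a bounded direction $\dot\eta$. The variation of $Z$ solves the linear equation above with source $Z\dot\eta$. By Duhamel's formula and (2.4), the variation of the arrival time is

$$\dot T(x,y)=-\mathbf E_{t,x}\int_0^t\frac{\dot\eta(\zeta_s)}{w(s,\gamma_s)}\,ds,\qquad t=T(x,y). \tag{2.5}$$

## 3 The lead of one solution over another

Let $u,\tilde u$ be two solutions in the same environment, and let $\Delta$ be the lead defined in Section 1.1. All characteristics in this section are those of $u$.

**Theorem 3.1.** *Let $\varepsilon$ be small enough and $n$ large. Let $\mathcal C=[s_0,t_0]\times I$, where $0\le s_0\le t_0\le n$ and $I$ is a compact interval. Assume that on $\mathcal C$ the function $\tilde T(x,u(t,x))$ is defined and takes values in $[\sqrt n,n]$. Then, for $x_0\in I$ and $\lambda>0$,*
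$$\mathbf P_{t_0,x_0}\Big(\gamma_s\in I\text{ for all }s\in[s_0,t_0],\ \ \Delta(s_0,\gamma_{s_0})\ge\Delta(t_0,x_0)+\lambda\Big)\le C\exp\big(-\lambda(\log n)^{-C}\big).$$

To prove this we construct a supersolution of $\mathcal A$ close to $\Delta$. Define $f$ by
$$f(0)=0,\qquad f'(Y)=\log\big(1+(e-1)e^{Y/4}\big).$$
Then $f'(0)=1$ and $f''=\frac14(1-e^{-f'})$. Writing $\varphi=f'(Y)$, we have

$$0<f''\le\tfrac14\min(1,\varphi),\qquad f\ge cY_+^2-C,\qquad |f|\lesssim(1+\varphi)|\varphi-1|. \tag{3.1}$$

Moreover, $|\varphi-1|\asymp|Y|$ for $Y\ge-1$, and $|\varphi-1|\asymp1$ for $Y\le-1$.

Next, set
$$Q=w-\tfrac12p^2,\qquad \psi=Q+\sqrt Q.$$
By Lemma 2.1, $\max(\frac34,\frac w3)\le Q\le w$. Hence $\psi\asymp w$, and $\psi':=d\psi/dQ$ lies in $[1,2]$. By (2.2), $\mathcal LQ=a^2+O(\varepsilon w)$, and therefore

$$(\mathcal L-\eta_y)\psi\ge a^2+\frac{Q_x^2}{4Q^{3/2}}-C\varepsilon w. \tag{3.2}$$

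For shifts $\sigma\ge-t$ and $r\in\mathbb R$, define
$$Y=\tilde u(t+\sigma,x+r)-u(t,x)-r\,p(t,x),\qquad G=-\sigma w+f(Y)+\tfrac12\psi r^2 .$$
A tilde denotes a quantity attached to $\tilde u$ and evaluated at $(t+\sigma,x+r)$. Derivatives in $t$ and $x$ are taken at fixed $(\sigma,r)$. We abbreviate
$$q=\tilde p-p,\qquad m=\sqrt\varphi\,|q|,\qquad d=|\varphi-1|.$$

**Lemma 3.2.** *There is $c>0$ such that the following holds for $\varepsilon$ small enough. At every point where $G_\sigma=G_r=0$, there is $k\in\mathbb R$ with*
$$(\mathcal L-\eta_y)G-2kG_{xr}-k^2G_{rr}\ge c\,(m^2+d^2).$$

*Proof.* The conditions $G_\sigma=G_r=0$ read

$$\varphi\tilde w=w,\qquad \varphi q+\psi r=0. \tag{3.3}$$

In particular $\varphi\lesssim w$ and $|r|w\lesssim\varphi|q|$. With $\vartheta=|r|(1+|p|)$, we also get
$$\vartheta^2\lesssim wr^2\lesssim m^2/\tilde w\lesssim m^2 .$$

*Step 1: the term $(\mathcal L-\eta_y)G$.* By (1.1) and (2.2),
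$$\mathcal LY=q^2+\tilde\eta-\eta-r(\eta_x+p\eta_y),\qquad Y_x=q-ra.$$
Since $(\mathcal L-\eta_y)w=0$, it follows that
$$(\mathcal L-\eta_y)G=m^2-f''(q-ra)^2+\tfrac12r^2(\mathcal L-\eta_y)\psi+\mathcal R,$$
where
$$\mathcal R=\varphi\big(\tilde\eta-\eta-r\eta_x-rp\eta_y\big)-\eta_yf.$$
We claim that

$$|\mathcal R|\lesssim\varepsilon(m^2+d^2),\qquad \varphi|\tilde\eta-\eta|\lesssim\varepsilon(m+d). \tag{3.4}$$

Note that $\tilde\eta=\eta(x+r,u+Y+rp)$.

- If $|Y|\le1$, Taylor's formula gives $\mathcal R=\eta_y(\varphi Y-f)+O(\varepsilon(Y^2+\vartheta^2))$ and $|\tilde\eta-\eta|\lesssim\varepsilon(|Y|+\vartheta)$. Here $|\varphi Y-f|\lesssim Y^2\lesssim d^2$.
- If $|Y|>1$, then $1+\varphi\lesssim d$ and $|f|\lesssim d^2$. We use $|\mathcal R|\lesssim\varepsilon(\varphi+\varphi\vartheta+|f|)$ and $|\tilde\eta-\eta|\le2\varepsilon$.

This proves (3.4). By (3.1), $f''(q-ra)^2\le\frac12m^2+\frac12r^2a^2$. The last term is cancelled by the $a^2$ in (3.2), so

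$$(\mathcal L-\eta_y)G\ge\tfrac12m^2+\frac{r^2Q_x^2}{8Q^{3/2}}-C\varepsilon(m^2+d^2). \tag{3.5}$$

*Step 2: the second derivatives.* From $G_r=\varphi q+\psi r$ we get
$$G_{rr}=f''q^2+\varphi\tilde a+\psi,\qquad G_{xr}=f''q(q-ra)+\varphi(\tilde a-a)+\psi'Q_xr .$$
By (2.3) and (3.3), $|G_{rr}|\lesssim m^2+w$ and $|f''q(q-ra)|\lesssim m^2$. The equations for $u$ and $\tilde u$, together with (3.3), give
$$\varphi(\tilde a-a)=(1-\varphi)w-m^2-2\varphi pq-\varphi(\tilde\eta-\eta).$$
Here $|\varphi pq|\lesssim m\sqrt{\varphi w}\lesssim mw$. Hence

$$G_{xr}=(1-\varphi)w+\psi'Q_xr+O(m^2+mw+\varepsilon d). \tag{3.6}$$

*Step 3: the choice of $k$.* Take $k=c_0(\varphi-1)/w$, with $c_0\in(0,1)$ to be chosen. Then $|k|w=c_0d$ and $|k|\lesssim c_0\min(1,d)$. Consequently $k^2|G_{rr}|\lesssim c_0^2(m^2+d^2)$, and
$$|2k\psi'Q_xr|\le\frac{r^2Q_x^2}{8Q^{3/2}}+Ck^2Q^{3/2}\le\frac{r^2Q_x^2}{8Q^{3/2}}+Cc_0^2d^2 .$$
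Combining these bounds with (3.5) and (3.6), the expression in the lemma is at least
$$\tfrac12m^2+2c_0d^2-C\big(c_0m^2+c_0md+c_0^2d^2+\varepsilon(m^2+d^2)\big).$$
Since $Cc_0md\le\frac12c_0d^2+\frac12C^2c_0m^2$, it suffices to choose first $c_0$ and then $\varepsilon$ small. ∎

*Proof of Theorem 3.1.* Let $\Theta=G/w$ and $\Theta^*(t,x)=\inf_{\sigma,r}\Theta$. We first show that, on $\mathcal C$,

$$\Delta-C(\log n)^2\le\Theta^*\le\Delta. \tag{3.7}$$

The upper bound follows by taking $r=0$ and choosing $\sigma$ so that $Y=0$.

For the lower bound, note that $t+\sigma=\tilde T(x+r,u+Y+rp)$. As $\tilde T$ is $2$-Lipschitz and increasing in its second variable,
$$-\sigma\ge\Delta-2|r|(1+|p|)-2Y_+ .$$
By (3.1) and $\psi\ge w/3$, we obtain
$$\Theta\ge\Delta-C(1+p^2+w)+c\big(r^2+Y_+^2/w\big),$$
and Lemma 2.2 gives (3.7).

The same estimates show that, on $\{\Theta\le\Delta\}$, both $|r|$ and $t+\sigma-\tilde T(x,u)$ are at most $(\log n)^C$. On this set we also have $-\sigma\le\Delta+C$, because $f$ is bounded below. The infimum is therefore attained, within a fixed compact set on which $0<t+\sigma\le2n$, and $\Theta^*$ is continuous.

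At a minimiser, (3.3) holds and
$$\Theta_x=\frac{\varphi(q-ra)+\frac12\psi'Q_xr^2}{w}-\Big(f+\tfrac12\psi r^2\Big)\frac{w_x}{w^2}.$$
By Lemma 2.2 and (3.3), each of $\varphi,1/\varphi,|p|,|\tilde p|,|a|,w,|w_x|,|Q_x|$ is at most $(\log n)^C$. Moreover $|q|+|r|\le(\log n)^Cm$ and $|f|\le(\log n)^Cd$. We can thus choose $K=(\log n)^{-C'}$, with $C'\ge2$, such that at every minimiser

$$Kw\,\Theta_x^2\le c\,(m^2+d^2), \tag{3.8}$$

where $c$ is the constant of Lemma 3.2.

Let $e^{Kv}$ solve $\mathcal Ae^{Kv}=0$ in $\mathcal C$, with $v=\Theta^*$ on the parabolic boundary. Then $\mathcal Av=Kv_x^2$. We claim that $v\le\Theta^*$.

If not, then for some $\delta>0$ the function $v-\Theta^*-\delta(t-s_0)$ has a positive maximum away from the parabolic boundary. Choose a minimiser $(\sigma,r)$ at that point. Then $v-\Theta-\delta t$ has a maximum in all four variables $(t,x,\sigma,r)$. Hence $G_\sigma=G_r=0$, $v_x=\Theta_x$, $v_t\ge\Theta_t+\delta$, and, for every $k$,
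$$v_{xx}\le\Theta_{xx}+2k\Theta_{xr}+k^2\Theta_{rr}=\Theta_{xx}+w^{-1}\big(2kG_{xr}+k^2G_{rr}\big).$$
With the $k$ of Lemma 3.2, and using (3.8),
$$Kv_x^2=\mathcal Av\ge\delta+w^{-1}\big((\mathcal L-\eta_y)G-2kG_{xr}-k^2G_{rr}\big)\ge\delta+Kv_x^2 ,$$
which is a contradiction.

Now $e^{Kv(t_0,x_0)}$ is the expectation of $e^{K\Theta^*}$ at the point where the characteristic leaves $\mathcal C$. The theorem follows from $v\le\Theta^*$, (3.7) and Markov's inequality. ∎

We now fix $\varepsilon_0$ so that Lemmas 2.1 and 3.2 hold for $\varepsilon\le\varepsilon_0$.

## 4 Integration by parts along translations

Let $D$ be the Malliavin derivative with respect to $\xi$, and let $\mathbb D^{1,2}$ be its domain [N]. For $e\in\mathbb R^2$ we write $\partial_e$ for the derivative in the direction $e$, and $F_r=F(\xi(\cdot+re))$.

**Lemma 4.1.** *Let $e\ne0$ and $F,G\in\mathbb D^{1,2}$, with $\mathbb E\|\partial_eDF\|_{L^2}^2<\infty$. Then*
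$$\mathbb E[(F_r-F)G]=-\int_0^r\mathbb E\langle\partial_eDF_{r'},DG\rangle\,dr',\qquad \lim_{r\to\infty}\mathbb E[F_rG]=\mathbb EF\,\mathbb EG.$$

*Proof.* Let $f_j,g_j$ be the symmetric kernels in the chaos expansions of $F$ and $G$. The kernels $f_j^r$ of $F_r$ are obtained by translating every argument by $re$, and $\mathbb E[F_rG]=\sum_jj!\langle f_j^r,g_j\rangle$.

By symmetry, the derivative in $r$ of the $j$-th term is $-j\,j!\langle\partial_ef_j^r,g_j\rangle$, where $\partial_e$ acts on the first argument. By the Cauchy–Schwarz inequality these derivatives are summable, uniformly in $r$. Their sum is $-\mathbb E\langle\partial_eDF_r,DG\rangle$. The limit holds because $f_j^r\to0$ weakly for $j\ge1$. ∎

### 4.1 Encounters of two characteristics

Let $\gamma,\gamma'$ be independent characteristics of the same solution, in a fixed environment, started at times $t,t'\le n$. Write $\mathbf P$ for their joint law. Let $\tau$ be the largest $s\le t\wedge t'$ with $\gamma_s=\gamma'_s$, and set $\tau=0$ if there is none. Thus $\tau$ is their first meeting as time runs backwards.

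**Lemma 4.2.** *For fixed $R\ge1$ and large $n$,*
$$\int_0^t\!\!\int_0^{t'}\mathbf P\big(s\vee s'>\tau,\ |\zeta_s-\zeta'_{s'}|\le R\big)\,ds'\,ds\le\exp\big(C(\log n)^{2/3}\big).$$

*Proof.* We have $T(\zeta_s)=s$ and $T$ is $2$-Lipschitz, so only pairs with $|s-s'|\le2R$ contribute. Set $\ell=(\log n)^{2/3}$. Pairs not contained in $[\ell,t\wedge t'-\ell]$ contribute $O(\ell)$. By symmetry we may assume that $h=s-s'>0$.

*Step 1: reduction to equal times.* Let $L=C\sqrt{\log n}$. Suppose that $|x-x'|\le R$ and $u(s,x)\le u(s',x')+R$. We claim that

$$\mathbf P_{s,x}\big(|\gamma_{s'}-x'|\le L\big)\ge e^{-C\sqrt{\log n}}. \tag{4.1}$$

By (C2) and Lemma 2.2, the density of $\gamma_{s'}$ at $y$ is at least
$$c(\log n)^{-2}P_h(x-y)\,e^{u(s',y)-u(s,x)}.$$

If $h\ge(\log n)^{-1/2}$, integrate over $|y-x'|\le1/\log n$. There $u(s',y)\ge u(s,x)-C$ and $P_h(x-y)\ge e^{-C\sqrt{\log n}}$.

If $h<(\log n)^{-1/2}$, note that the measure $P_h(x-y)e^{u(s',y)}dy$ has mass at least $ce^{u(s,x)}$. Since $|p|\lesssim\log n$, its normalisation lies stochastically between the Gaussian laws with variance $2h$ and means $x\pm Ch\log n$. So half of its mass is within $L$ of $x'$. This proves (4.1).

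Set $X=\gamma'-\gamma$. Condition on $\gamma'$ and on $\gamma|_{[s,t]}$, which determine the event $\{\tau<s\}$. Then (4.1) gives
$$\mathbf P\big(\tau<s,\ |\zeta_s-\zeta'_{s'}|\le R\big)\le e^{C\sqrt{\log n}}\Big(\mathbf P(s'\le\tau<s)+\mathbf P\big(\tau<s',\ |X_{s'}|\le L\big)\Big).$$

*Step 2: equal times.* Let $s\in[\ell,t\wedge t'-\ell]$ and $M=C\sqrt{\ell\log n}$. By (C1),
$$\mathbf P\big(|X_{s+\ell}+X_{s-\ell}-2X_s|>M\big)\le Ce^{C\ell-cM^2/\ell}\le n^{-1}.$$
If $\tau<s$, then $X_s$ and $X_{s+\ell}$ have the same sign. Up to probability $n^{-1}$, the event $\{\tau<s,\ |X_s|\le L\}$ is therefore contained in
$$B=\big\{\tau<s,\ X_sX_{s-\ell}\le L(2L+M)\big\}.$$

The event $B$ depends only on the paths outside $(s-\ell,s)$. The difference of two independent Brownian bridges of duration $\ell$, going from $X_s$ to $X_{s-\ell}$, hits zero with probability $\exp(-(X_sX_{s-\ell})_+/2\ell)$. Since $L(2L+M)/\ell\lesssim\ell$, (C1) gives $\mathbf P(B)\le e^{C\ell}\,\mathbf P(s-\ell\le\tau<s)$. Thus
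$$\mathbf P\big(\tau<s,\ |X_s|\le L\big)\le n^{-1}+e^{C\ell}\,\mathbf P(s-\ell\le\tau<s).$$
Finally, $\int\mathbf P(s-\ell\le\tau<s)\,ds\le\ell$, and the term $\mathbf P(s'\le\tau<s)$ is integrated in the same way. ∎

### 4.2 Moment bounds

Fix $\theta$ and $h\ge0$, and take $e=(1,\theta)$ and $F=T_\theta(0,h)$. Then $F_r=T_\theta(r,\theta r+h)$, and $F_r\le2h$ by (2.1).

The derivative $D\eta(\zeta)$ is the function
$$z\mapsto\int\rho_2(\zeta-z')\,\Phi'\big((\rho_1*\xi)(z')\big)\,\rho_1(z'-z)\,dz'.$$
It is bounded in $C^1$ by a deterministic constant. It is supported within a deterministic distance $R/2$ of $\zeta$, where we may take $R\ge1$.

By (2.5), $F$ is Gâteaux differentiable and uniformly Lipschitz in Cameron–Martin directions. A bounded functional with these properties belongs to $\mathbb D^{1,2}$, and its Malliavin derivative is its Gâteaux derivative [ES]. Hence
$$DF_r=-\mathbf E_{F_r,r}\int_0^{F_r}\frac{D\eta(\zeta_s)}{w(s,\gamma_s)}\,ds ,$$
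and Lemma 4.1 applies. Set $\Gamma(r,r')=\langle\partial_eDF_r,DF_{r'}\rangle$. Then

$$\Gamma(r,r')=\mathbf E\iint\frac{\mathcal K(\zeta_s,\zeta'_{s'})}{w(s,\gamma_s)\,w(s',\gamma'_{s'})}\,ds\,ds',\qquad \mathcal K(\zeta,\zeta')=\langle\partial_eD\eta(\zeta),D\eta(\zeta')\rangle, \tag{4.2}$$

where $\gamma$ and $\gamma'$ start from $(F_r,r)$ and $(F_{r'},r')$. The kernel $\mathcal K$ is bounded and vanishes for $|\zeta-\zeta'|>R$. Integrating by parts shows that it is *antisymmetric*.

By the strong Markov property, given the two paths above time $\tau$, their parts below $\tau$ are independent and identically distributed. The region $s,s'\le\tau$ therefore contributes nothing to (4.2). For large $n\ge2h$, Lemma 4.2 gives the deterministic bound

$$|\Gamma(r,r')|\le\Lambda_n:=\exp\big(C(\log n)^{2/3}\big). \tag{4.3}$$

Without using the cancellation, we also have

$$|\Gamma(r,0)|\lesssim\iint_{|s-s'|\le2R}\mathbf P\big(|\gamma_s-\gamma'_{s'}|\le R\big)\,ds\,ds'. \tag{4.4}$$

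By (C3), there is $C_0\ge2$ such that $|\Gamma(r,0)|\lesssim he^{-r}$ for $h\ge1$ and $r\ge C_0h$.

**Proposition 4.3.** *For every integer $k\ge1$, every $r>0$ and all large $n\ge2h$,*
$$\|F-\mathbb EF\|_{2k}^2\le2k\int_0^\infty\|\Gamma(r',0)\|_k\,dr',\qquad \|F_r-F\|_{2k}^2\le4kr\Lambda_n .$$
*In particular, $F-\mathbb EF\prec h^{1/2}$, uniformly over $\theta$ in compact sets.*

*Proof.* Apply Lemma 4.1 with $G=(F-\mathbb EF)^{2k-1}$ and let $r\to\infty$. This gives
$$\mathbb E(F-\mathbb EF)^{2k}=(2k-1)\int_0^\infty\mathbb E\big[(F-\mathbb EF)^{2k-2}\,\Gamma(r',0)\big]\,dr',$$
and Hölder's inequality yields the first bound.

For the second, take $G=(F_r-F)^{2k-1}$ and use $|\Gamma(r',r)-\Gamma(r',0)|\le2\Lambda_n$. The last claim follows from the first bound, (4.3) and the decay of $\Gamma(r,0)$ for $r\ge C_0h$. ∎

## 5 The effective Hamiltonian

We first show that the non-random error is no larger than the random one. Let $\mu_\theta(h)=\mathbb ET_\theta(0,h)$.

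**Lemma 5.1.** *The limit $1/H(\theta)=\lim_{h\to\infty}\mu_\theta(h)/h$ exists, and $|H(\theta)-1-\theta^2|\le\varepsilon$. Let $\alpha\in(0,\frac12]$, and suppose that $T_\theta(0,h)-\mu_\theta(h)\prec h^\alpha$ uniformly over some set of pairs $(\theta,h)$ with $\theta$ bounded. Then, uniformly over the same set,*

$$T_\theta(0,h)-h/H(\theta)\prec h^\alpha. \tag{5.1}$$

*In particular, (5.1) always holds with $\alpha=\frac12$.*

*Proof.* Drop the index $\theta$, and put $S=h^{\alpha+\kappa}$ with $\kappa>0$ small. By stationarity, the Lipschitz bound on $T$ and a union bound, the following holds with probability $1-O(h^{-A})$:
$$u(\mu(h)-S,x)\le\theta x+h\le u(\mu(h)+S,x)\qquad\text{for all }|x|\le h^5. \tag{5.2}$$

Let $u'$ be the solution started from $\theta x+h$. We compare it with $u(\mu(h)\pm S+\cdot\,,\cdot)$. At time zero, all three functions are within $Ch$ of $\theta x$ on the whole line.

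The map $Z\mapsto(1+\eta(x,\log Z))Z$ is $2$-Lipschitz. So the difference of the exponentials of two of these functions solves a heat equation with potential bounded by $2$. At $x=0$ and at times $t\le2h^4$, the initial data in $|x|>h^5$ contribute at most $e^{-ch^6}$ to this difference.

On the event (5.2), the ordering therefore persists at $x=0$ up to an additive error $1$. Since $w\ge\frac34$, the arrival time $T'$ of $u'$ satisfies
$$|T(0,h+h')-\mu(h)-T'(0,h+h')|\le S+2\qquad\text{for }0\le h'\le h^4 .$$
Now $T'(0,h+h')$ has the law of $T(0,h')$, and all these times are $O(h^4)$. Taking expectations gives
$$|\mu(h+h')-\mu(h)-\mu(h')|\le2S.$$
Dividing $N$ by $h$ with remainder and iterating, we get

$$\Big|\frac{\mu(N)}N-\frac{\mu(h)}h\Big|\lesssim h^{\alpha+\kappa-1}\qquad\text{for }N\in[h^2,h^4]. \tag{5.3}$$

By Proposition 4.3, (5.3) holds with $\alpha=\frac12$ for all large $h$. Applying it along $h,h^2,h^4,\dots$ shows that the limit exists and that $|\mu(N)/N-1/H|\lesssim N^{-1/2+\kappa}$. The bound on $H$ comes from (2.1).

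For general $\alpha$, combine this estimate at $N=h^2$ with (5.3) to get $|\mu(h)-h/H|\lesssim h^{\alpha+\kappa}+h^{2\kappa}$. ∎

### 5.1 Location of the characteristics

Let $C_1,C_2$ be large constants, fixed in the proof below. A solution with initial condition $\theta x+b$ is called *$S$-flat at scale $n$* if
$$\Big|T(x,y)-\frac{y-\theta x-b}{H(\theta)}\Big|\le S\qquad\text{whenever }|x|\le C_2n,\quad 0\le y-\theta x-b\le C_2n .$$

Suppose that (5.1) holds with some $\alpha\ge\frac13$ for $n^{1/3}\le h\le C_2n$. Then, for all $\kappa,A>0$, such a solution is $n^{\alpha+\kappa}$-flat with probability $1-O(n^{-A})$. This follows from stationarity, the Lipschitz bound and a union bound. Heights below $n^{1/3}$ are covered by (2.1).

**Proposition 5.2.** *Let $u$ and $\tilde u$ start from $\theta x$ and $\theta'x-C_1n$, and suppose that both are $S$-flat at scale $n$. Let $0\le s\le t\le n$ and $|x|\le n$. Then, with $\mathbf P_{t,x}$-probability at least $1-e^{-(\log n)^2}$,*

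$$(\theta'-\theta)(\gamma_s-x)\le(t-s)\big(H(\theta')-H(\theta)\big)+C\big(S+(\log n)^C\big). \tag{5.4}$$

*Proof.* By (C3), the characteristic stays in $I=[-Cn,Cn]$ except with probability $e^{-n}$. Choose $C_1$ so that $u(t',y)\ge\theta'y-C_1n+n$ on $[0,n]\times I$. On this set, $\tilde T(y,u(t',y))$ lies between $cn$ and $Cn$. Choose $C_2$ so that flatness applies at all the points involved.

Flatness of $u$ gives $u(t',y)=\theta y+t'H(\theta)+O(S)$. Flatness of $\tilde u$ then gives
$$\Delta(t',y)=\frac{(\theta'-\theta)y+\big(H(\theta')-H(\theta)\big)t'-C_1n}{H(\theta')}+O(S).$$
Apply Theorem 3.1 with $Cn$ in place of $n$, and with $\lambda$ a large power of $\log n$. ∎

**Corollary 5.3.** *The function $H$ is convex.*

*Proof.* Let $\theta_-<\theta<\theta_+$. By Lemma 5.1, for large $n$ there is an environment in which Proposition 5.2 applies with $S=n^{2/3}$ to both $\theta'=\theta_-$ and $\theta'=\theta_+$. Take $s=x=0$ and $t=n$. Some value of $\gamma_0$ satisfies both inequalities (5.4), so
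$$\frac{H(\theta)-H(\theta_-)}{\theta-\theta_-}-o(1)\le\frac{\gamma_0}n\le\frac{H(\theta_+)-H(\theta)}{\theta_+-\theta}+o(1).$$
Letting $n\to\infty$ proves the claim. ∎

A convex function on $\mathbb R$ is twice differentiable almost everywhere, so almost every slope is regular.

## 6 Proof of the main results

Let $\theta_\star$ be regular. By convexity, $H$ is differentiable at $\theta_\star$, and with $v=H'(\theta_\star)$ we have

$$H(\theta)=H(\theta_\star)+v(\theta-\theta_\star)+O\big((\theta-\theta_\star)^2\big). \tag{6.1}$$

The characteristic at one slope is controlled by the fluctuations at nearby slopes. We therefore iterate the following statement.

**Property $\mathcal P(\alpha)$.** *For every $K>0$, the bound (5.1) holds uniformly over $|\theta-\theta_\star|\le Kh^{-1/3}$.*

By Lemma 5.1, $\mathcal P(\frac12)$ holds.

**Proposition 6.1.** *Let $\alpha\in[\frac13,\frac12]$. Then $\mathcal P(\alpha)$ implies $\mathcal P(\frac\alpha2+\frac16)$.*

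*Proof.* Fix $K$, a small $\kappa>0$ and a large $A$. Let $|\theta-\theta_\star|\le Kh^{-1/3}$, and set $n=C_0h$ and $\delta=n^{-1/3}$.

For all $h'\le C_2n$, the slopes $\theta$ and $\theta\pm\delta$ are within $K'(h')^{-1/3}$ of $\theta_\star$, where $K'$ does not depend on $h$. By $\mathcal P(\alpha)$, the three solutions started from $\theta x$ and $(\theta\pm\delta)x-C_1n$ are $n^{\alpha+\kappa}$-flat at scale $n$ on an event $\mathcal G$ of probability $1-O(n^{-A})$.

By (6.1), $H(\theta\pm\delta)-H(\theta)=\pm v\delta+O(\delta^2)$. Apply Proposition 5.2 with $\theta'=\theta\pm\delta$ and divide by $\delta$. On $\mathcal G$, for $s\le t\le n$ and $|x|\le n$, we obtain

$$|\gamma_s-x-v(t-s)|\lesssim n\delta+n^{\alpha+\kappa}\delta^{-1}\lesssim n^{\alpha+1/3+\kappa} \tag{6.2}$$

with $\mathbf P_{t,x}$-probability at least $1-2e^{-(\log n)^2}$.

Set $W=n^{\alpha+1/3+2\kappa}$ and let $W\le r\le n$. The two characteristics in (4.4) start at the positions $r$ and $0$. On $\mathcal G$, their starting times differ by at most $2n^{\alpha+\kappa}$. When both satisfy (6.2), at times that differ by at most $2R$, they are at distance at least $r/2>R$. Hence

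$$|\Gamma(r,0)|\lesssim ne^{-(\log n)^2}\qquad\text{on }\mathcal G,\text{ for }W\le r\le n. \tag{6.3}$$

For $r<W$, and outside $\mathcal G$, we use (4.3). For $r>n$ we use $|\Gamma(r,0)|\lesssim he^{-r}$. Since $A$ is arbitrary, for every $k$,
$$\int_0^\infty\|\Gamma(r,0)\|_k\,dr\lesssim\Lambda_nW .$$
As $\Lambda_n=n^{o(1)}$ and $\kappa$ is arbitrary, Proposition 4.3 gives $T_\theta(0,h)-\mu_\theta(h)\prec h^{\alpha/2+1/6}$. Lemma 5.1 concludes the proof. ∎

The iterates of $\alpha\mapsto\frac\alpha2+\frac16$, started at $\frac12$, converge to $\frac13$. So $\mathcal P(\alpha)$ holds for all $\alpha>\frac13$. By the definition of $\prec$, this is $\mathcal P(\frac13)$.

*Proof of Theorem 1.1.* The function $H$ is given by Lemma 5.1, and it is convex by Corollary 5.3. If $u_\theta$ is $S$-flat at scale $t$, then evaluating $T_\theta$ at $(0,u_\theta(t,0))$ gives
$$|u_\theta(t,0)-tH(\theta)|\le H(\theta)S.$$
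Lemma 5.1 thus yields the bound $t^{1/2}$ for every $\theta$, and $\mathcal P(\frac13)$ yields the bound $t^{1/3}$ for regular $\theta$.

The variance estimate follows from this and (2.1). The almost sure estimate follows from the Borel–Cantelli lemma at integer times, since $u_\theta$ is increasing in $t$.

It remains to bound the increments. By Proposition 4.3, stationarity and a union bound over integer heights,
$$\sup_{0\le h\le Ct}\big|T_\theta(x,\theta x+h)-T_\theta(0,h)\big|\prec|x|^{1/2}.$$
Take $h=u_\theta(t,0)$. Then $u_\theta(t',x)=\theta x+u_\theta(t,0)$ for some $t'$ with $t'-t\prec|x|^{1/2}$. By Lemma 2.2, replacing $t'$ by $t$ changes $u_\theta(\cdot,x)$ by at most $C(\log t)^2|t'-t|$. ∎

*Proof of Theorem 1.2.* Since $\mathcal P(\frac13)$ holds, we may take $\alpha=\frac13$ and $\theta=\theta_\star$ in the proof of Proposition 6.1. The first claim is then (6.2). For the second, Lemma 4.1 gives
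$$\operatorname{Cov}(F_r,F)=\int_r^\infty\mathbb E\,\Gamma(r',0)\,dr'.$$
For $r\ge W=n^{2/3+2\kappa}$, this is smaller than any power of $1/h$, by (6.3), (4.3) and the exponential decay beyond $n$. ∎
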